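\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\Pr{\mathbb P}
\def\L{\mathbf L}
\def\ve{\varepsilon}

\title{\bf Vanishing Viscosity Solutions for Triangular Systems\\ of Conservation Laws with Bounded Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study triangular systems of $n$ conservation laws in one space dimension. The characteristic speeds are assumed to be separated, and each flux is nonlinear, to some finite order, in its own unknown. For every $n$, and for initial data that are merely bounded, we prove that uniformly bounded viscous approximations converge strongly, at an algebraic rate, to a unique limit, which is a weak solution. On an invariant cube the limits form a semigroup, H\"older continuous from a weak norm of the data into $\L^1_{loc}$. The proof uses no bound on the total variation and no entropy for the system.

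Convergence persists when the first two families are resonant, provided that the first equation is convex and carries no viscosity. An example shows that three resonant families can destroy continuous dependence.
\end{abstract}

\section{Introduction}

This paper deals with the Cauchy problem for a triangular system
\begin{equation}\label{sys}
\partial_t u_k+\partial_xF_k(u_1,\dots,u_k)=0\quad(k=1,\dots,n),\qquad u(0,x)=\bar u(x),
\end{equation}
with smooth fluxes and bounded measurable data. We ask whether the solutions of
\begin{equation}\label{vis}
\partial_t u_k+\partial_xF_k(u_1,\dots,u_k)=\ve\,\partial_{xx}u_k\quad(k=1,\dots,n),\qquad u(0,x)=\bar u(x)
\end{equation}
have a unique limit as $\ve\to0$. The $k$-th equation is a scalar law with flux $F_k(v,\omega)$, where the unknown is $\omega=u_k$ and $v=(u_1,\dots,u_{k-1})$ is a coefficient, discontinuous in both $t$ and $x$.

For small BV data the question was answered by Bianchini and Bressan, first for a triangular model \cite{BB1} and then for all strictly hyperbolic systems \cite{BB2}; see also \cite{HJ,Sp}. Much less is known for $\L^\infty$ data. The theorems of Glimm--Lax \cite{GL} and DiPerna \cite{DP} concern two equations, and the results for larger systems need a special structure, as in Temple or rich systems \cite{BG,Se}. With three equations, interacting oscillations can amplify the total variation without bound \cite{JMR}, and large solutions can blow up \cite{J}.

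Triangular systems of two equations have been studied beyond the BV setting in \cite{BCGJ,KMR} and by Bressan, Guerra and Shen \cite{BGS}, whose paper is our starting point. Building on \cite{GS}, they prove that a scalar law with a \emph{regulated} coefficient has a unique vanishing viscosity limit, and that this limit is a weak solution if the coefficient also has bounded variation in $x$. This covers $n=2$, resonance included, when the first equation is inviscid and suitably nonlinear. The argument cannot simply be iterated, because it gives neither of the two properties for $u_2$. Our purpose is to identify a regularity property that does pass from each equation to the next.

Let the unknown range over the cube $\Omega=[0,1]^n$; any other box is reduced to this one by an affine change of variables. We use three assumptions.
\begin{itemize}
\item[\bf(A1)] {\it For every $k$, the values $F_k(v,0)$ and $F_k(v,1)$ do not depend on $v$.}
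\item[\bf(A2)] {\it The compact intervals $I_k\doteq\partial_\omega F_k([0,1]^k)$ are pairwise disjoint.}
\item[\bf(A3)] {\it There is $m\ge2$ such that $\sum_{i=2}^m|\partial_\omega^iF_k|>0$ on $[0,1]^k$, for every $k$.}
\end{itemize}
Assumption (A1), taken from \cite{BGS}, serves only to keep the solutions in $\Omega$. Assumption (A2) is strict hyperbolicity, uniformly over the cube. Assumption (A3) allows inflection points; for analytic fluxes it says that no map $F_k(v,\cdot)$ is affine. All three hold for
$F_k=c_k\omega+a_k(v)g_k(\omega)$, if $a_k>0$ is smooth, $g_k\not\equiv0$ is analytic with $g_k(0)=g_k(1)=0$, and the constants $c_k$ are far enough apart.

Our results are the following.
\begin{itemize}
\item Under (A2) and (A3), every family of solutions of \eqref{vis} with values in $\Omega$ and fixed initial data converges, as $\ve\to0$, to a weak solution of \eqref{sys}. No subsequence is extracted, and for some $\theta>0$ one has
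\[
\frac1t\int_{a-t}^{a+t}|u^\ve(t,x)-u(t,x)|\,dx\le C\Big(\frac\ve t\Big)^\theta\qquad(t>0,\ a\in\R).
\]
The constants depend only on the fluxes (Theorem~\ref{t:main}).
\item If (A1) also holds, the limits form a semigroup on all measurable data with values in $\Omega$. Solutions gain a fractional derivative at every positive time, and depend H\"older continuously on the \emph{primitive} of the data (Theorem~\ref{t:semi}).
\item The resonant system of \cite{BGS} with a convex first equation can be followed by any number of further equations, and the limit is still unique (Theorem~\ref{t:res}). On the other hand, continuous dependence can fail when three families are resonant.
\end{itemize}
We know of no earlier result of this kind for $n\ge3$ and $\L^\infty$ data outside the special classes mentioned above.

As in \cite{BGS}, we compare solutions of the Hamilton--Jacobi equations satisfied by the integrated functions. A change of the coefficient in the $k$-th equation is felt only along $k$-characteristics, and these cross the waves of all earlier families. It is therefore enough to control $u_1,\dots,u_{k-1}$ on one-dimensional sets transversal to their own waves. We prove a fractional estimate on all such sets, uniformly in $\ve$, by induction on $k$. The inductive step freezes the coefficient at an intermediate scale, a device familiar from elliptic regularity \cite{Ca}.

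Section 2 collects the parabolic estimates. Section 3 contains the induction, which is the main part of the proof. Section 4 derives convergence and stability, Section 5 deals with resonance, and Section 6 lists what remains open.

\section{Comparison estimates for parabolic equations}

A {\bf viscous solution} is a mild solution of \eqref{vis} with values in $\Omega$. It is smooth for $t>0$, with bounded derivatives away from $t=0$. The scaling $(t,x,\ve)\mapsto(t,x,\ve)/T$ allows us to work with $0\le t\le1$, and we take $0<\ve\le1$. Until Section 5 we assume (A2) and (A3). Let $L\ge1$ satisfy $I_k\subset[-L,L]$, and let $g\in\,]0,1]$ be a lower bound for the distances between these intervals. Constants $C$ depend on the fluxes and on the fixed parameters $c,\eta,\kappa,\kappa_0$ introduced below, but never on $\ve$ or on the data.

A primitive $\bar U$ of $\bar u$ determines an integrated function $U$, with $U_x=u$ and
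\begin{equation}\label{HJ}
\partial_tU_k+F_k(v,\partial_xU_k)=\ve\,\partial_{xx}U_k,\qquad U(0,\cdot)=\bar U.
\end{equation}
Since $u$ and $F(u)$ are bounded, Duhamel's formula gives
\begin{align}
|U(t,x)-U(t',x)|&\le C\big(|t-t'|+\sqrt{\ve|t-t'|}\big),\label{time}\\
|u(t,x+r)-u(t,x)|&\le C\big(r/\min\{t,\ve\}\big)^{1/2}.\label{hol}
\end{align}
For \eqref{hol}, apply the formula on the time interval $[t-\min\{t,\ve\},t]$ and use the heat kernel bounds
$\|\partial_x^iG^\ve(s,\cdot+r)-\partial_x^iG^\ve(s,\cdot)\|_{\L^1}\le C(\ve s)^{-i/2}(r/\sqrt{\ve s})^{1/2}$, $i=0,1$.

Regularity will be measured by the averages and differences
\[
u^{[r]}(t,x)\doteq\frac1r\int_x^{x+r}u(t,y)\,dy,\qquad d_ru(t,x)\doteq\big|u^{[r]}(t,x+r)-u^{[r]}(t,x)\big|.
\]
Note that $r\,d_ru=|U(t,x+2r)-2U(t,x+r)+U(t,x)|$ and $|u^{[2r]}-u^{[r]}|=\frac12d_ru$. Hence, writing $z=(t,x)$ and $z'=(t',x')$,
\begin{align}
|u_k-u_k^{[R]}|&\le\sum_{i\ge1}d_{2^{-i}R}\,u_k\qquad(t>0),\label{dyad}\\
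|u^{[R]}(z)-u^{[R]}(z')|&\le\frac CR\big(|z-z'|+\sqrt{\ve|t-t'|}\big).\label{avg}
\end{align}

\begin{definition}
A {\bf $k$-path} is a continuous random process $X$, on a time interval of length at most $1$, such that
\[
X(\tau)-X(\tau')=\int_{\tau'}^\tau b(s)\,ds+\sqrt{2\ve}\,\big(B(\tau)-B(\tau')\big),
\]
where $b$ takes values in $I_k$ and $B$ has the increments of a Brownian motion. A realization is {\bf $(\eta,\ell)$-good} if
$\sqrt{2\ve}\,|B(\tau)-B(\tau')|\le\eta\max\{|\tau-\tau'|,\ell\}$ for all $\tau,\tau'$.
\end{definition}

On a good path, for all $\tau,\tau'$ there is $\lambda\in I_k$ with
\begin{equation}\label{good}
|X(\tau)-X(\tau')-\lambda(\tau-\tau')|\le\eta\max\{|\tau-\tau'|,\ell\}.
\end{equation}
Divide the time interval into consecutive pieces of length $\ell\le1$. The path is good if $\sqrt{2\ve}\,B$ oscillates by at most $\eta\ell/3$ on each piece. It thus fails to be good with probability at most $C\ell^{-1}\exp(-\eta^2\ell/C\ve)$. In particular, for fixed $\eta,\kappa>0$,
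\begin{equation}\label{bad}
\ve\le\ell^{1+\kappa}\qquad\Longrightarrow\qquad\Pr\{X\text{ is not }(\eta,\ell)\text{-good}\}\le C\ell^2.
\end{equation}

We extend $F_k(v,\cdot)$ continuously outside $[0,1]$, with a fixed slope belonging to $I_k$. The extension is Lipschitz in $(v,\omega)$, and its difference quotients in $\omega$ lie in $I_k$.

\begin{lemma}\label{l:comp}
Let $V,\tilde V$ be continuous on $[t_0,t]\times\R$ and uniformly Lipschitz in $x$. Assume that for times $>t_0$ they are classical solutions of
\[
V_t+F_k(v,V_x)=\ve V_{xx},\qquad\tilde V_t+F_k(\tilde v,\tilde V_x)=\ve\tilde V_{xx},
\]
with continuous coefficients $v,\tilde v$ valued in $[0,1]^{k-1}$. Then for every $x$ there is a $k$-path with $X(t)=x$ such that
\[
|V-\tilde V|(t,x)\le\E\,|V-\tilde V|(t_0,X(t_0))+C\,\E\int_{t_0}^t|v-\tilde v|(\tau,X(\tau))\,d\tau.
\]
\end{lemma}

\begin{proof}
The difference $W=V-\tilde V$ solves $W_t+bW_x-\ve W_{xx}=F_k(\tilde v,\tilde V_x)-F_k(v,\tilde V_x)$, with $b$ a Borel function valued in $I_k$. By Girsanov's theorem, $dY=-b(t-s,Y)\,ds+\sqrt{2\ve}\,dB$ has a weak solution with $Y(0)=x$. Apply It\^o's formula to $W(t-s,Y(s))$ and put $X(\tau)=Y(t-\tau)$.
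\end{proof}

The next lemma is a viscous form of the regularizing effect of nonlinearity \cite{LPT}. Its proof follows the quantitative compensated compactness method of Golse and Perthame \cite{GP}, applied to Tartar's functional \cite{T}.

\begin{lemma}\label{l:reg}
Let $f=F_k(v_0,\cdot)$ with $v_0$ constant. Let $w$ be a solution of $w_t+f(w)_x=\ve w_{xx}$ on $[0,1]\times\R$, with values in $[0,1]$ and bounded derivatives. Then, with $\phi(x)=1/\cosh x$,
\[
\int_0^1\!\!\int|w(t,x+h)-w(t,x)|^{2m}\phi(x)\,dx\,dt\le Ch\qquad(0<h\le1).
\]
\end{lemma}

\begin{proof}
Write $\|\cdot\|$ for the norm of $\L^2(\phi\,dx\,dt)$ and $D\psi=\psi(t,x+h)-\psi(t,x)$. Multiplying the equation by $w\phi$ gives $\ve\|w_x\|^2\le C$. Let $q'=(f')^2$ and $W=\int_x^{x+h}w\,dy$, so that $0\le W\le h$ and $W_x=Dw$. Writing $Df$, $Dq$ for $D(f(w))$, $D(q(w))$, we have
\[
(W\,Df)_t+(W\,Dq)_x=Dw\,Dq-(Df)^2+\ve(Dw)_xDf+\ve W(Df)_{xx}-\ve W\,D\big(f''(w)w_x^2\big).
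\]
Integrate against $\phi$, moving one derivative off $(Df)_{xx}$. Since $\|Dw\|+\|Df\|\le Ch\|w_x\|$ and $\|(Dw)_x\|+\|(Df)_x\|\le C\|w_x\|$, we obtain
\[
\iint\big[Dw\,Dq-(Df)^2\big]\phi\,dx\,dt\le Ch\big(1+\ve\|w_x\|^2\big)\le Ch.
\]
If $J$ is the interval between $w(t,x)$ and $w(t,x+h)$, the bracket equals
$\frac12\iint_{J\times J}(f'(\xi)-f'(\xi'))^2d\xi\,d\xi'$. This is at least $|J|^{2m}/C$. For short intervals the bound follows from (A3), Taylor's formula, and the equivalence of norms on polynomials of degree $\le m-1$ modulo constants. For the others it follows because the double integral increases with $J$.
\end{proof}

\section{Regularity on transversal sets}

A set is called $\delta$-separated if its points have mutual distances at least $\delta$.

\begin{definition}
Let $0<c<1$. A set $\Gamma\subset\R^2$ is {\bf $(k,c)$-transversal} if its diameter is at most $1/c$ and
\[
|x-x'-\lambda(t-t')|\ge c\,|z-z'|\qquad\text{for all }z,z'\in\Gamma,\quad\lambda\in I_1\cup\dots\cup I_k.
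\]
\end{definition}

Horizontal segments are examples. For $\lambda\in I_1$, the projection $z\mapsto x-\lambda t$ is bi-Lipschitz on a transversal set. Ordering the points by their projections, one obtains two facts.
\begin{itemize}
\item[(T1)] A $\delta$-separated transversal set has at most $C\max\{1,s/\delta\}$ points in any set of diameter $s$. It can be split into at most $C\max\{1,s/\delta\}$ subsets that are $s$-separated.
\item[(T2)] A transversal set meets at most $C/\rho$ squares of a grid of side $\rho\le1$.
\end{itemize}
The property to be propagated depends on an exponent $\alpha\in\,]0,1/2]$.
\begin{itemize}
\item[$(\mathbf P_k)$] {\it For each $c$ there is $C$ such that, for every viscous solution, every $0<r\le1$, and every $r$-separated $(k,c)$-transversal set $\Gamma\subset\{r^\alpha\le t\le1\}$,}
\[
r\sum_{z\in\Gamma}d_ru_k(z)\le Cr^\alpha.
\]
\end{itemize}
It remains true if $\alpha$ is decreased. By (T1), it implies that for every $\delta$-separated $(k,c)$-transversal set $\Gamma\subset\{s^\alpha\le t\le1\}$ one has
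\begin{equation}\label{Pd}
\delta\sum_{z\in\Gamma}d_su_k(z)\le C\max\{1,\delta/s\}\,s^\alpha.
\end{equation}
We first treat a constant coefficient, on a small square.

\begin{lemma}\label{l:frozen}
Let $0<r\le\ell\le\rho\le1/2$ and $\ve\le\ell^{1+\kappa}$. Let $Q=[t_Q,t_Q+\rho[\,\times[x_Q,x_Q+\rho[$. For $t\ge t_Q-\rho$, let $w$ be a solution of $w_t+F_k(v_0,w)_x=\ve w_{xx}$, with $v_0$ constant, with values in $[0,1]$ and bounded derivatives. If $\Gamma\subset Q$ is $r$-separated and $(k,c)$-transversal, then
\[
r\sum_{z\in\Gamma}d_rw(z)\le C\rho\,\frac\ell r\Big(\frac r\rho\Big)^{1/(2m)}.
\]
\end{lemma}

\begin{proof}
Put $p(t,x)=w(t,x+r)-w(t,x)$. By Lemma~\ref{l:reg}, rescaled by $\rho$, and H\"older's inequality, there is $t_*\in[t_Q-\rho,t_Q]$ such that
\begin{equation}\label{tstar}
\int|p(t_*,y)|\,e^{-|y-x_Q|/\rho}\,dy\le C\rho\,(r/\rho)^{1/(2m)}.
\end{equation}
The function $p$ solves $p_t+(bp)_x=\ve p_{xx}$, with $b$ smooth and valued in $I_k$. This is the Fokker--Planck equation of the $k$-path $dX=b\,dt+\sqrt{2\ve}\,dB$. Write $\E_y$, $\Pr_y$ when $X(t_*)=y$, and let $N$ be the number of points $z=(t_z,x_z)\in\Gamma$ with $X(t_z)\in[x_z,x_z+r]$. Since the evolution preserves positivity,
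\begin{equation}\label{count}
r\sum_{z\in\Gamma}d_rw(z)\le\sum_{z\in\Gamma}\int_{x_z}^{x_z+r}|p(t_z,y)|\,dy\le\int|p(t_*,y)|\,\E_yN\,dy.
\end{equation}
Suppose that the path is $(c/2,\ell)$-good and that $z,z'$ are both counted. Transversality and \eqref{good} give
$c|z-z'|\le r+\frac c2(|z-z'|+\ell)$, hence $|z-z'|\le C\ell$. By (T1), $N\le C\ell/r$ on good paths, and $N\le C\rho/r$ on all paths. Since $\ve\le\rho$, the Gaussian tail bound gives $\Pr_y\{N\ge1\}\le Ce^{-2|y-x_Q|/\rho}$. By \eqref{bad} and the Cauchy--Schwarz inequality,
\[
\E_yN\le C\,\frac\ell r\,e^{-|y-x_Q|/\rho}.
\]
Insert this in \eqref{count} and use \eqref{tstar}.
\end{proof}

The second lemma controls an earlier component along paths of a later family. The paths may be attached to the points of a transversal set.

\begin{lemma}\label{l:paths}
Let $j<k$ and assume $(\mathbf P_j)$ with exponent $\alpha$. Given $c$ and $\kappa_0>0$, there are $K,C$ with the following property. Let $0<\rho,R\le1$ and $\ve\le\rho^{1+\kappa_0}$. Let $\Gamma$ be $(j,c)$-transversal and $K\rho$-separated. For each $z\in\Gamma$ let $X^z$ be a $k$-path on an interval $[t_z^-,t_z]\subset[R^\alpha,1]$ of length at most $\rho$, with $X^z(t_z)=x_z$. Then
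\begin{equation}\label{pathest}
\sum_{z\in\Gamma}\E\int_{t_z^-}^{t_z}|u_j-u_j^{[R]}|(\tau,X^z(\tau))\,d\tau\le CR^{\alpha/8}.
\end{equation}
\end{lemma}

\begin{proof}
Let $J_s$ be the sum in \eqref{pathest}, with $d_su_j$ in place of $|u_j-u_j^{[R]}|$. By \eqref{dyad} it suffices to prove $J_s\le Cs^{\alpha/8}$ for $s\le R$. We may realize the paths on a product space. By (T1), the sum of their durations is at most $C$. Set $\kappa=\alpha/4$.

\smallskip\noindent{\bf 1.} Suppose that $\ve\ge s^{1-\kappa}$. On the paths we have $\tau\ge R^\alpha\ge s^{1-\kappa}$. Hence \eqref{hol} gives $d_su_j\le Cs^{\kappa/2}$, and $J_s\le Cs^{\alpha/8}$.

\smallskip\noindent{\bf 2.} Suppose that $\ve<s^{1-\kappa}$, and put $\ell=\min\{\rho,s^{1-2\kappa}\}$. Then $\ve\le\ell^{1+\min\{\kappa,\kappa_0\}}$ and $\ell^2\le s$. By \eqref{bad}, the paths that are not $(g/2,\ell)$-good contribute at most $Cs$ to $J_s$.

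Fix a realization and $\vartheta\in[0,\ell[$. Let $\Gamma_\vartheta$ consist of the points $(\tau,X^z(\tau))$ such that $X^z$ is good and $t_z-\tau\in\{\vartheta,\vartheta+\ell,\vartheta+2\ell,\dots\}$. We claim that $\Gamma_\vartheta$ is $\ell$-separated and $(j,c')$-transversal, where $c'$ depends only on $c$ and the fluxes.

Two points on the same path have times at least $\ell$ apart. By \eqref{good}, the speed of the segment joining them is within $g/2$ of $I_k$. It is therefore bounded by $L+1$ and at distance at least $g/2$ from $I_1\cup\dots\cup I_j$. Next, a good path $X^z$ stays within distance $(L+2)\rho$ of $z$. If $K\ge4(L+1)(L+2)/c$, two points on different paths thus satisfy the transversality inequality with constant $c/4$, and are at least $\rho$ apart. The diameter of $\Gamma_\vartheta$ is at most $1/c+2(L+2)$. This proves the claim.

Apply \eqref{Pd} to $\Gamma_\vartheta$ with $\delta=\ell$, and average over $\vartheta$. The good paths contribute at most $C\max\{1,\ell/s\}s^\alpha\le Cs^{\alpha-2\kappa}$. Hence $J_s\le Cs^{\alpha/2}$ in this case.
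\end{proof}

\begin{theorem}\label{t:P}
There is $\alpha>0$ such that $(\mathbf P_1),\dots,(\mathbf P_n)$ hold with exponent $\alpha$.
\end{theorem}

\begin{proof}
{\bf 1.} Assume $(\mathbf P_j)$ for all $j<k$, with exponent $\alpha$; if $k=1$, take $\alpha=1/2$. Set
\[
\sigma=\frac\alpha{64},\qquad\kappa=\frac\sigma{8m},\qquad\rho=r^{1-\sigma},\qquad\ell=r^{1-2\kappa},\qquad R=\rho^{1/2}.
\]
We prove $(\mathbf P_k)$ with exponent $\kappa/2$. Let $\Gamma\subset\{r^{\kappa/2}\le t\le1\}$ be $r$-separated and $(k,c)$-transversal. Since $r\,\#\Gamma\le C$, we may assume that $r$ is so small that $\rho\le1/2$ and $r^{\kappa/2}-2\rho\ge R^\alpha$.

If $\ve\ge r^{1-\kappa}$, then \eqref{hol} gives $d_ru_k\le Cr^{\kappa/2}$ on $\Gamma$, and we are done. From now on $\ve<r^{1-\kappa}$, so that $\ve\le\ell^{1+\kappa}$ and $\ve\le\rho^{1+\sigma/2}$.

\smallskip\noindent{\bf 2.} Take a grid of side $\rho$, and let $Q$ range over the squares that meet $\Gamma$. There are at most $C/\rho$ of them, each containing at most $C\rho/r$ points of $\Gamma$. Let $(t_Q,x_Q)$ be the lower left corner of $Q$ and put $v_Q=v^{[R]}(t_Q,x_Q)$. Let $W_Q$ solve
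\[
W_t+F_k(v_Q,W_x)=\ve W_{xx},\qquad W(t_Q-\rho,\cdot)=U_k(t_Q-\rho,\cdot).
\]
By the maximum principle, $w_Q=\partial_xW_Q$ takes values in $[0,1]$. Define
\[
e_Q^i\doteq\max_{(t,x)\in\Gamma\cap Q}|U_k-W_Q|(t,x+ir),\qquad i=0,1,2.
\]
Since $r\,d_r$ is a second difference of the integrated function,
\begin{equation}\label{split}
r\sum_{z\in\Gamma}d_ru_k(z)\le\sum_Qr\sum_{z\in\Gamma\cap Q}d_rw_Q(z)+C\,\frac\rho r\sum_Q\big(e_Q^0+e_Q^1+e_Q^2\big).
\end{equation}
By Lemma~\ref{l:frozen}, the first term on the right is at most
$C(\ell/r)(r/\rho)^{1/(2m)}=Cr^{2\kappa}$. For $k=1$ the second term vanishes.

\smallskip\noindent{\bf 3.} Let $k>1$, fix $i$, and let $z_Q$ be a point $(t,x+ir)$ at which $e_Q^i$ is attained. Lemma~\ref{l:comp} gives a $k$-path $X^Q$ ending at $z_Q$, of duration at most $2\rho$, such that
\[
e_Q^i\le C\,\E\int\big(|v-v^{[R]}|+|v^{[R]}-v_Q|\big)(\tau,X^Q(\tau))\,d\tau.
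\]
By \eqref{avg} and $\ve\le\rho$, the second integrand has expectation at most $C\rho/R$. Summed over $Q$, it contributes at most $C\rho/R$.

The points $z_Q$ form a translate of a subset of $\Gamma$, so they are $(j,c)$-transversal for every $j<k$. Sorting the squares by the residues of their grid coordinates, we split these points into a bounded number of $2K\rho$-separated sets. Apply Lemma~\ref{l:paths}, with $2\rho$ in place of $\rho$, to each set and each component of $v$. This gives
\begin{equation}\label{key}
\sum_Q\E\int|v-v^{[R]}|(\tau,X^Q(\tau))\,d\tau\le CR^{\alpha/8}.
\end{equation}
Hence $\sum_Qe_Q^i\le C\rho^{\alpha/16}=C\rho^{4\sigma}$. The last term in \eqref{split} is then at most $Cr^{-\sigma+4\sigma(1-\sigma)}\le Cr^\sigma$. This proves $(\mathbf P_k)$ with exponent $\kappa/2$.
\end{proof}

From now on $\alpha$ is the exponent of Theorem~\ref{t:P}.

\begin{corollary}
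Every viscous solution satisfies
\begin{equation}\label{fixed}
\int_{-2}^2|u-u^{[R]}|(1,x)\,dx\le CR^\alpha\qquad(0<R\le1).
\end{equation}
\end{corollary}

\begin{proof}
Apply $(\mathbf P_k)$ to the horizontal set $\{(1,y+ir):i\in\mathbb Z,\ |i|r\le3\}$ and average over $y\in[0,r[$. This gives $\int_{-2}^2d_ru_k(1,x)\,dx\le Cr^\alpha$. Now use \eqref{dyad}.
\end{proof}

\section{The unique vanishing viscosity limit}

Let $u,\hat u$ be viscous solutions with viscosities $\ve,\hat\ve$ and integrated functions $U,\hat U$. Put
\[
\epsilon=\ve+\hat\ve,\qquad\delta_k(A)\doteq\sup\big\{|U_k-\hat U_k|(t,x):0\le t\le1,\ |x|\le A\big\}.
\]

\begin{lemma}\label{l:stab}
For $A>0$, $A'=A+L+2$ and $0<R\le1$,
\begin{equation}\label{stab}
\delta_k(A)\le\sup_{|x|\le A'}|U_k-\hat U_k|(0,x)+C\Big(R^{\alpha/8}+\frac{\sqrt\epsilon}{R^2}+\frac1R\sum_{j<k}\delta_j(A')\Big).
\end{equation}
\end{lemma}

\begin{proof}
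By \eqref{time} we may assume $\epsilon<R$. Let $V$ and $\hat V$ solve
\[
V_t+F_k(v^{[R]},V_x)=\ve V_{xx},\qquad\hat V_t+F_k(v^{[R]},\hat V_x)=\hat\ve\hat V_{xx},
\]
with the same coefficient $v^{[R]}$ and the same initial data $U_k(0,\cdot)$. They are obtained as mild solutions and are classical for $t>0$ by Schauder theory. Comparing each with its translates by Lemma~\ref{l:comp}, we get $|V_x|,|\hat V_x|\le C/R$.

\smallskip\noindent{\bf 1.} Apply Lemma~\ref{l:paths} with $\rho=1$ and with $\Gamma$ a single point. Since the times $\tau\le R^\alpha$ contribute at most $CR^\alpha$, every $k$-path in $[0,1]$ with a given endpoint satisfies
\begin{equation}\label{onepath}
\E\int|v-v^{[R]}|(\tau,X(\tau))\,d\tau\le CR^{\alpha/8}.
\end{equation}
By Lemma~\ref{l:comp}, $|U_k-V|\le CR^{\alpha/8}$.

\smallskip\noindent{\bf 2.} We compare $V$ and $\hat V$ by doubling the variables, as in \cite{CL}. For $\nu>0$, the function
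\[
V(t,x)-\hat V(t,y)-\frac{(x-y)^2}{2\sqrt\epsilon}-Mt-\nu\sqrt{1+x^2}
\]
attains its maximum on $[0,1]\times\R^2$. Suppose that this happens at some $t>0$. There $\hat V_y=(x-y)/\sqrt\epsilon$, so $|x-y|\le C\sqrt\epsilon/R$. Moreover $|V_x-\hat V_y|\le\nu$, $V_{xx}\le\epsilon^{-1/2}+\nu$ and $\hat V_{yy}\ge-\epsilon^{-1/2}$. The equations give
\[
M\le V_t-\hat V_t\le\frac CR|x-y|+\sqrt\epsilon+C\nu\le C\frac{\sqrt\epsilon}{R^2}+C\nu.
\]
For larger $M$ the maximum is thus attained at $t=0$, where it is at most $\sqrt\epsilon/2$. Letting $\nu\to0$ and exchanging the two functions, we obtain $|V-\hat V|\le C\sqrt\epsilon/R^2$.

\smallskip\noindent{\bf 3.} Let $|x|\le A$. By Lemma~\ref{l:comp}, and by \eqref{onepath} for $\hat u$,
\[
|\hat V-\hat U_k|(t,x)\le\E\,|U_k-\hat U_k|(0,X(0))+CR^{\alpha/8}+C\,\E\int_0^t|v^{[R]}-\hat v^{[R]}|(\tau,X(\tau))\,d\tau.
\]
Here $|X(\tau)|\le A+L+Y$, where $Y=\sqrt{2\hat\ve}\,\sup_\tau|B(\tau)-B(t)|$ satisfies $\E Y\le C\sqrt\epsilon$. By Lipschitz continuity, the first term is at most the supremum in \eqref{stab} plus $C\,\E Y$. The last integrand is at most $\frac2R\sum_{j<k}\delta_j(A')$ if $Y\le1$, and at most $CY$ otherwise. Adding the three steps gives \eqref{stab}.
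\end{proof}

We now return to arbitrary times and viscosities.

\begin{theorem}\label{t:main}
Assume {\rm(A2)} and {\rm(A3)}. There are $\theta,C,\Lambda>0$, depending only on the fluxes, with the following property. Let $u,\hat u$ be solutions of \eqref{vis} on $[0,t]\times\R$ with values in $\Omega$, with viscosities $\ve,\hat\ve\in\,]0,t]$ and arbitrary measurable initial data. For $a\in\R$ put
\[
\Delta\doteq\sup_{|x-a|\le\Lambda t}\Big|\int_a^x\big(u(0,y)-\hat u(0,y)\big)\,dy\Big|.
\]
Then, for all $h\in\R$,
\begin{align}
\frac1t\int_{a-t}^{a+t}|u(t,x+h)-u(t,x)|\,dx&\le C\Big(\frac{|h|}t\Big)^\theta,\label{M1}\\
\frac1t\int_{a-t}^{a+t}|u(t,x)-\hat u(t,x)|\,dx&\le C\Big(\frac{\ve+\hat\ve+\Delta}t\Big)^\theta.\label{M2}
\end{align}
In particular, if the solutions $u^\ve$ with initial data $\bar u$ remain in $\Omega$ on $[0,T]$ for all small $\ve$, they converge in $\L^1_{loc}(\R)$, for each $t\in[0,T]$, to a weak solution of \eqref{sys}.
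\end{theorem}

\begin{proof}
By translation and scaling we take $a=0$ and $t=1$. For $|h|\le1$, \eqref{fixed} bounds the left side of \eqref{M1} by $CR^\alpha+C|h|/R$. Choosing $R=|h|^{1/2}$ proves \eqref{M1}, which is trivial for $|h|>1$.

For \eqref{M2} we may assume $\zeta\doteq\epsilon+\Delta\le1$. Normalize $U(0,0)=\hat U(0,0)$ and set
\[
A_k=2+(n-k)(L+2),\qquad\Lambda=A_0,\qquad\gamma_k=\tfrac12(\alpha/32)^k.
\]
We claim that $\delta_k(A_k)\le C\zeta^{\gamma_k}$. If this holds for all smaller indices, then $\sum_{j<k}\delta_j(A_{k-1})\le C\zeta^{\gamma_{k-1}}$, and the claim follows from \eqref{stab} with $R=\zeta^{\gamma_{k-1}/4}$. Thus $|U-\hat U|\le C\zeta^{\gamma_n}$ for $|x|\le2$. By \eqref{fixed},
\[
\int_{-1}^1|u-\hat u|(1,x)\,dx\le CR^\alpha+C\zeta^{\gamma_n}/R\qquad(0<R\le1).
\]
Choosing $R=\zeta^{\gamma_n/2}$ proves \eqref{M2} with $\theta=\alpha\gamma_n/2$.

For fixed data $\Delta=0$, so the family $u^\ve(t,\cdot)$ is Cauchy in $\L^1_{loc}$. Dominated convergence allows us to pass to the limit in the weak formulation of \eqref{vis}.
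\end{proof}

\begin{theorem}\label{t:semi}
Assume {\rm(A1)--(A3)}, and let $\mathcal D$ be the set of all measurable functions from $\R$ into $\Omega$. For every $\bar u\in\mathcal D$ and $t\ge0$ the limit $S_t\bar u\doteq\lim_{\ve\to0}u^\ve(t,\cdot)$ exists in $\L^1_{loc}$. Moreover:
\begin{itemize}
\item[(i)] The estimates \eqref{M1} and \eqref{M2} remain valid when $u$, $\hat u$ or both are such limits, the corresponding viscosity being replaced by $0$.
\item[(ii)] $S_{t+s}=S_tS_s$ on $\mathcal D$.
\item[(iii)] The map $t\mapsto S_t\bar u$ is a weak solution of \eqref{sys}, continuous from $[0,\infty[$ into $\L^1_{loc}$.
\end{itemize}
\end{theorem}

\begin{proof}
Solve the equations \eqref{vis} one after the other. By (A1), the constants $0$ and $1$ solve the $k$-th equation for any coefficient. By comparison, $u^\ve$ exists for all times and remains in $\Omega$. Theorem~\ref{t:main} gives the limit, the weak formulation and (i).

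For (ii), apply \eqref{M2} to $u^\ve(s+\cdot,\cdot)$ and to the trajectory starting from $S_s\bar u$. The quantity $\Delta$ tends to zero with $\ve$.

Continuity at $t>0$ follows from the weak continuity given by \eqref{time} and the compactness given by \eqref{M1}. Finally, let $a$ be a Lebesgue point of $\bar u$. Comparing with the constant solution $\bar u(a)$ we have $\Delta=o(t)$, so \eqref{M2} gives
\[
\frac1t\int_{-t}^t|S_t\bar u(a+y)-\bar u(a)|\,dy\to0\qquad\text{as }t\to0.
\]
Integrate in $a$ over a bounded interval. By dominated convergence and the continuity of translations in $\L^1_{loc}$, we get $S_t\bar u\to\bar u$.
\end{proof}

Two consequences of (i) are worth recording. Weak$^*$ convergence of the data implies strong convergence of the solutions at every positive time. Also, if $\bar u$ is periodic with period $P$, then $\Delta\le CP$ in the comparison with its mean value. The solution therefore decays to this mean, in the averaged $\L^1$ norm, at the rate $(P/t)^\theta$.

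\section{Systems with resonance}

We now allow the first two families to have overlapping speeds. We use the following result from \cite[Theorems 3.8 and 5.1]{BGS}.

\begin{quote}\it
Let $u_1$ be a bounded entropy solution of a scalar law whose flux has positive second derivative. Let $F_2$ be smooth, with $F_2(\cdot,0)=0$ and $F_2(\cdot,1)$ constant. For fixed integrable data with values in $[0,1]$, let $u_2^\ve$ solve $\partial_tu_2+\partial_xF_2(u_1,u_2)=\ve\partial_{xx}u_2$. Then $\int_{-\infty}^xu_2^\ve(t,y)\,dy$ converges uniformly on $[0,T]\times\R$ as $\ve\to0$.
\end{quote}

\begin{theorem}\label{t:res}
Assume {\rm(A1)}, {\rm(A3)} and $F_1''>0$. In place of {\rm(A2)}, assume only that the sets $I_1\cup I_2,\ I_3,\dots,I_n$ are pairwise disjoint. Given $\bar u\in\mathcal D$, let $u_1$ be the entropy solution of the first equation in \eqref{sys}, and let $u_2^\ve,\dots,u_n^\ve$ solve the remaining equations in \eqref{vis}. Then, as $\ve\to0$, the whole family $(u_1,u_2^\ve,\dots,u_n^\ve)$ converges in $\L^1_{loc}(\R)$, for every $t\ge0$, to a weak solution of \eqref{sys}.
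\end{theorem}

\begin{proof}
{\bf 1.} By scaling it suffices to consider $t=1$. For the moment give the first equation a viscosity $\ve_1\in\,]0,\ve]$. Property $(\mathbf P_1)$ holds, being uniform in the viscosity, and \eqref{avg} remains valid. Oleinik's inequality $\partial_xu_1\le C/t$, which is also uniform in $\ve_1$ \cite{O}, gives
\[
u_1^{[R]}(t,x)-CR/t\ \le\ u_1(t,x)\ \le\ u_1^{[R]}(t,x-R)+CR/t.
\]
Hence, for $t\ge R^\alpha$,
\begin{equation}\label{ole}
|u_1-u_1^{[R]}|(t,x)\le d_Ru_1(t,x-R)+CR^{1/2}.
\end{equation}
In Sections 3 and 4, the conditions $\ve_1=\ve$ and $I_1\cap I_2=\emptyset$ entered only through Lemma~\ref{l:paths} with $j=1$. We replace that lemma in the two cases that occur.

\smallskip\noindent{\bf 2.} Let $k\ge3$. Both in Theorem~\ref{t:P} and in Lemma~\ref{l:stab} we had $\ve<R$. By \eqref{ole}, to prove \eqref{pathest} for $j=1$ it is enough to bound the single term $J_R$, along the paths translated by $-R$. Since $\ve<R^{1-\kappa}$, step 2 of the proof of Lemma~\ref{l:paths} applies. That step uses only $(\mathbf P_1)$ and the distance between $I_k$ and $I_1$.

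\smallskip\noindent{\bf 3.} Let $k=2$. We only need \eqref{key}, where $\ve\le\rho=R^2$. By \eqref{ole} and \eqref{avg}, along the path $X^Q$ we have
\[
\E\,|u_1-u_1^{[R]}|(\tau,X^Q(\tau))\le d_Ru_1\big(z_Q-(0,R)\big)+CR^{1/2}.
\]
The points $z_Q$ split into a bounded number of $\rho$-separated $(1,c)$-transversal sets. By \eqref{Pd} with $\delta=\rho$ and $s=R$, the left side of \eqref{key} is at most $CR^\alpha$.

We conclude that \eqref{fixed} holds, and that \eqref{stab} holds for $k\ge3$, uniformly in $\ve_1$.

\smallskip\noindent{\bf 4.} Let $\ve_1\to0$, keeping the other viscosities fixed. The first component converges to the entropy solution. The others converge in turn, because for short times the Duhamel map is a contraction in $\L^1(e^{-|x|}dx)$ and depends continuously on the coefficient. The integrated functions converge locally uniformly. Hence \eqref{fixed}, and \eqref{stab} for $k\ge3$, hold for the solutions in the statement.

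Consider two of them, with viscosities $\ve,\hat\ve$ and the same initial primitive. Then $\delta_1=0$. We claim that $\delta_2(A)\to0$ as $\ve,\hat\ve\to0$, for every $A$. For integrable $\bar u_2$ this is the result quoted above, after subtracting a constant from $F_2$. In general, replace $\bar u_2$ by zero outside $[-N,N]$. By Lemma~\ref{l:comp}, applied before letting $\ve_1\to0$, this changes $U_2$ on $[0,1]\times[-A,A]$ by an amount that vanishes as $N\to\infty$, uniformly in the viscosities. This proves the claim.

In \eqref{stab}, let first $\ve,\hat\ve\to0$ and then $R\to0$. By induction, $\delta_k(A)\to0$ for all $k$ and $A$. Together with \eqref{fixed}, this gives strong convergence. The limit is then a weak solution.
\end{proof}

\noindent{\bf Example.} With three resonant families, continuous dependence can be lost. Take
\[
F_1=u_1(1-u_1),\qquad F_2=u_2(1-u_2),\qquad F_3=\Big(1-\tfrac12(u_1-u_2)^2\Big)\,u_3(1-u_3).
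\]
Then (A1) and (A3) hold, but $I_1=I_2=I_3$. For $d\ge0$ consider the data
\[
\bar u_1=\mathbf 1_{\{x>0\}},\qquad\bar u_2=\mathbf 1_{\{x>d\}},\qquad\bar u_3=1/2.
\]
The entropy solutions of the first two equations are these stationary shocks. If $d=0$, then $u_1^\ve=u_2^\ve$ and $u_3^\ve\equiv1/2$ for every $\ve$.

If $d>0$, let $u_3$ be \emph{any} weak solution of the third equation with values in $[0,1]$. It has a Lipschitz integrated function with $\partial_tU_3=-F_3$ and $U_3(0,x)=x/2$. On the strip $0<x<d$ we have $F_3\le1/8$, hence $U_3(1,0)\ge-1/8$. If these solutions converged to $1/2$ in $\L^1_{loc}$ as $d\to0$, then $U_3$ would converge locally uniformly to $x/2-t/4$, a contradiction. So no choice of weak solutions that agrees with the viscous limits, where these exist, is continuous at $d=0$.

\section{Concluding remarks}

The semigroup of Theorem~\ref{t:semi} can also be described without viscosity. Let $\ve\to0$ in step 1 of the proof of Lemma~\ref{l:stab}. By the stability of viscosity solutions, $U_k$ lies within $CR^{\alpha/8}$, for $t\le1$, of the Crandall--Lions solution of $V_t+F_k(v^{[R]},V_x)=0$ with the same data. The same solution of \eqref{sys} is thus obtained by solving the equations one at a time, smoothing the coefficient, and removing the smoothing. For data of small total variation it coincides with the solution of \cite{BB2}, being the limit of the same approximations.

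Several questions remain open. Without (A1), Theorem~\ref{t:main} is conditional on a uniform bound for the viscous solutions, as are the general compensated compactness theorems; we have not proved such a bound, even for small data. The finite order in (A3) is what makes the sum over scales in \eqref{dyad} converge, and we do not know whether it can be relaxed. The exponent $\theta$ decreases geometrically with $n$, and no attempt was made to optimize it. Finally, our positive result on resonance covers only the first two families. The example shows that Theorem~\ref{t:semi} cannot extend to arbitrary resonant systems, but it does not decide whether their viscous approximations converge.

\begin{thebibliography}{99}\small
\bibitem{BB1} S.~Bianchini and A.~Bressan, A case study in vanishing viscosity, {\it Discrete Contin. Dyn. Syst.} {\bf 7} (2001), 449--476.
\bibitem{BB2} S.~Bianchini and A.~Bressan, Vanishing viscosity solutions of nonlinear hyperbolic systems, {\it Ann. of Math.} {\bf 161} (2005), 223--342.
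\bibitem{BCGJ} C.~Bourdarias, A.~P.~Choudhury, B.~Guelmame and S.~Junca, Entropy solutions in $BV^s$ for a class of triangular systems involving a transport equation, {\it SIAM J. Math. Anal.} {\bf 54} (2022), 791--817.
\bibitem{BG} A.~Bressan and P.~Goatin, Stability of $L^\infty$ solutions of Temple class systems, {\it Differential Integral Equations} {\bf 13} (2000), 1503--1528.
\bibitem{BGS} A.~Bressan, G.~Guerra and W.~Shen, Vanishing viscosity solutions for conservation laws with regulated flux, {\it J. Differential Equations} {\bf 266} (2019), 312--351. Theorem numbers refer to arXiv:1805.01766.
\bibitem{Ca} L.~Caffarelli, Interior a priori estimates for solutions of fully non-linear equations, {\it Ann. of Math.} {\bf 130} (1989), 189--213.
\bibitem{CL} M.~G.~Crandall and P.-L.~Lions, Two approximations of solutions of Hamilton--Jacobi equations, {\it Math. Comp.} {\bf 43} (1984), 1--19.
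\bibitem{DP} R.~J.~DiPerna, Convergence of approximate solutions to conservation laws, {\it Arch. Rational Mech. Anal.} {\bf 82} (1983), 27--70.
\bibitem{GL} J.~Glimm and P.~D.~Lax, Decay of solutions of systems of nonlinear hyperbolic conservation laws, {\it Mem. Amer. Math. Soc.} {\bf 101} (1970).
\bibitem{GP} F.~Golse and B.~Perthame, Optimal regularizing effect for scalar conservation laws, {\it Rev. Mat. Iberoam.} {\bf 29} (2013), 1477--1504.
\bibitem{GS} G.~Guerra and W.~Shen, Vanishing viscosity and backward Euler approximations for conservation laws with discontinuous flux, arXiv:1803.00493.
\bibitem{HJ} B.~Haspot and A.~Jana, Viscous approximation of triangular system in 1-d with nonlinear viscosity, arXiv:2503.04640.
\bibitem{J} H.~K.~Jenssen, Blowup for systems of conservation laws, {\it SIAM J. Math. Anal.} {\bf 31} (2000), 894--908.
\bibitem{JMR} J.-L.~Joly, G.~M\'etivier and J.~Rauch, A nonlinear instability for $3\times3$ systems of conservation laws, {\it Comm. Math. Phys.} {\bf 162} (1994), 47--59.
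\bibitem{KMR} K.~H.~Karlsen, S.~Mishra and N.~H.~Risebro, Convergence of finite volume schemes for triangular systems of conservation laws, {\it Numer. Math.} {\bf 111} (2009), 559--589.
\bibitem{LPT} P.-L.~Lions, B.~Perthame and E.~Tadmor, A kinetic formulation of multidimensional scalar conservation laws and related equations, {\it J. Amer. Math. Soc.} {\bf 7} (1994), 169--191.
\bibitem{O} O.~A.~Oleinik, Discontinuous solutions of non-linear differential equations, {\it Amer. Math. Soc. Transl. (2)} {\bf 26} (1963), 95--172.
\bibitem{Se} D.~Serre, {\it Systems of Conservation Laws 2}, Cambridge University Press, 2000.
\bibitem{Sp} L.~V.~Spinolo, Vanishing viscosity solutions of a $2\times2$ triangular hyperbolic system with Dirichlet conditions on two boundaries, arXiv:math/0508142.
\bibitem{T} L.~Tartar, Compensated compactness and applications to partial differential equations, in {\it Nonlinear Analysis and Mechanics: Heriot-Watt Symposium IV}, Pitman, 1979, 136--212.
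\end{thebibliography}

\end{document}
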